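\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathscr O}
\newcommand{\cI}{\mathscr I}
\newcommand{\cM}{\mathscr M}
\newcommand{\cK}{\mathscr K}
\newcommand{\cR}{\mathscr R}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Db}{\mathrm D^{\mathrm b}}

\newtheorem{lemm}{Lemma}[section]
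\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}

\title{Lagrangian coverings and antisymplectic involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyper-K\"ahler manifold of $\mathrm{K3}^{[n]}$-type with an ample class of square $2$ is surface decomposable in the sense of Voisin. In particular it is covered by Lagrangian subvarieties. This establishes O'Grady's covering conjecture for locally complete families in every even dimension. We also show that, on the general such manifold, the positive component of the fixed locus of the associated antisymplectic involution is a component of a member of a Lagrangian covering family.
\end{abstract}

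\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a projective hyper-K\"ahler (HK) manifold $X$ of dimension $2n\ge4$, no general procedure is known that produces even one Lagrangian subvariety. O'Grady \cite{OG17} conjectured that $X$ nevertheless always has a \emph{Lagrangian covering family}. This is an irreducible complete family of effective $n$-cycles which sweeps out $X$ and whose general member is an integral Lagrangian subvariety. See \cite{Voi22} for the relation with the Lefschetz standard conjecture.

Voisin \cite{Voi18} proposed a stronger property. She calls $X$ \emph{surface decomposable} if there are smooth projective surfaces $\Sigma_1,\dots,\Sigma_n$ with holomorphic $2$-forms $\sigma_i$, a smooth projective variety $\Gamma$, and generically finite surjective morphisms
\[
X\xleftarrow{\ \phi\ }\Gamma\xrightarrow{\ \psi\ }\Sigma_1\times\dots\times\Sigma_n
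\qquad\text{with}\qquad \phi^*\sigma_X=\psi^*(\sigma_1+\dots+\sigma_n),
\]
where $\sigma_X$ is the symplectic form. Products of curves then give a Lagrangian covering family.

Both properties are obvious for Hilbert schemes of points on a K3 surface. The difficulty lies with locally complete polarized families, whose very general member has Picard rank one. Here the known results come from explicit projective models. Voisin proved surface decomposability for most of the explicit families, including Fano varieties of lines on cubic fourfolds, and covering families of double EPW cubes were constructed in \cite{FGLZ25}. Moduli spaces attached to cubic and Gushel--Mukai fourfolds are known to contain Lagrangian subvarieties in arbitrarily large dimension \cite{FGLZ24,LLPZ24}. To our knowledge, however, O'Grady's conjecture was not known for any locally complete family of manifolds of dimension greater than $10$.

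In this paper we prove both properties, for all $n$, for manifolds of $\mathrm{K3}^{[n]}$-type with a polarization of square $2$. These manifolds carry an antisymplectic involution. The search for covering families was one of the two reasons that led Flapan, Macr\`i, O'Grady and Sacc\`a to study its fixed locus \cite{FMOS22,FMOS23}.

\begin{exam}
For $n=2$ the general such manifold is a double EPW sextic, and a multiple of the fixed surface moves in a covering family \cite{Fer11,OG17}. For $n=4$ and divisibility $2$ one gets the LLSvS $8$-folds. Both are among the families treated in \cite{Voi18}.
\end{exam}

\subsection{Polarizations of square 2}

Let $X$ be of $\mathrm{K3}^{[n]}$-type, with Beauville--Bogomolov--Fujiki form $q_X$, and let $\lambda$ be an ample class with $q_X(\lambda)=2$. Its divisibility $\gamma=\dv(\lambda)$ is $1$ or $2$, and the second case requires $4\mid n$. For given $n\ge2$ and $\gamma$, the moduli space of pairs $(X,\lambda)$ is irreducible of dimension $20$, see \cite[Section~3]{Deb22}.

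We write $\tau_\lambda$ for the unique involution of $X$ which fixes $\lambda$ and acts as $-1$ on $\lambda^\perp\subset H^2(X)$. By \cite{FMOS22} its fixed locus has $\gamma$ connected components. If $\gamma=2$, one of them, $\Fix(\tau_\lambda)_-$, is a Fano manifold contained in the base locus of $|\lambda|$ \cite[Theorem~1.3, Corollary~3.6]{FMOS23}. The other component, or the only one if $\gamma=1$, is the \emph{positive} component $\Fix(\tau_\lambda)_+$.

\subsection{Surface decompositions}

\begin{theo}\label{thm:main1}
Let $(X,\lambda)$ be a polarized {\rm HK} manifold of $\mathrm{K3}^{[n]}$-type with $q_X(\lambda)=2$, of either divisibility. Then $X$ is surface decomposable.
\end{theo}

No generality assumption is made. By \cite[Introduction]{Voi18} we obtain the following.

\begin{coro}
Every such $X$ has a Lagrangian covering family. More generally, for each $1\le k\le n$ it is swept out by algebraically coisotropic subvarieties of codimension $k$.
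\end{coro}

\subsection{Moving the positive component}

It is asked in \cite{FMOS23} whether a multiple of $\Fix(\tau_\lambda)_+$ moves in a covering family. We prove that $\Fix(\tau_\lambda)_+$ does move once a residual Lagrangian cycle is added.

\begin{theo}\label{thm:main2}
Let $(X,\lambda)$ be a general polarized {\rm HK} manifold of $\mathrm{K3}^{[n]}$-type with $q_X(\lambda)=2$, of either divisibility. There exist an irreducible variety $U$, an \'etale morphism $e\colon U\to X$, and a smooth morphism $f\colon U\to\mathbb A^n$ with Lagrangian fibers, such that $e(f^{-1}(0))$ is a dense subset of $\Fix(\tau_\lambda)_+$. In particular, $\Fix(\tau_\lambda)_+$ is a component of a member of a Lagrangian covering family.
\end{theo}

We do not decide whether the residual cycle can be chosen to be a multiple of $\Fix(\tau_\lambda)_+$.

\subsection{Ideas of the proofs}

Surface decomposability is a Darboux theorem in the \'etale topology, so it can be checked at a single point. This lets us work near a special fiber. There we verify only open conditions, and we never need to control the global limit of a Lagrangian subvariety.

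The special fiber is $S^{[n]}$, where $S$ is a K3 surface with a line bundle $H$ of degree $2n$. We send sheaves on $S$ to complexes on $S^{[2]}$ by Addington's functor \cite{Add16}, and we show that the images are semiregular. By the theorem of Pridham and Perry \cite{Pri24,Per26}, they deform to twisted complexes on a general polarized deformation $Y$ of $S^{[2]}$. Thus $X$ becomes a moduli space of complexes on the fourfold $Y$, and $\tau_\lambda$ becomes derived duality. Deforming this functor is an idea of Markman and Mehrotra \cite{MM15}. For other HK manifolds realized as moduli spaces on fourfolds, see \cite{Bot24,OG26}.

On $S^{[n]}\times S^{[2]}$ there is the strange duality divisor, formed by the pairs of subschemes that lie on a common curve of $|H|$ (see \cite{OG05}). It parametrizes exact triangles, and so it deforms to a hypersurface $\Theta\subset X\times Y$. Exact triangles give Lagrangian correspondences, a principle for which we refer to \cite{BD21}. For us this means that the characteristic foliation of $\Theta$ has algebraic leaves.

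The surfaces come from uniruled divisors in $Y$, which we obtain from the regeneration theorem of Mongardi and Pacienza \cite{MP25}. We follow a leaf of $\Theta$ from one point of such a divisor to another. On the special fiber, this exchanges one of the $n$ points of a subscheme with a point of a surface. After $n$ exchanges we get a decomposition of $X\times X$, with opposite forms on the two factors, and from it a decomposition of $Y$. Curves moving on the surfaces of $Y$ then produce algebraic symplectic isotopies of $X$, and these prove Theorem~\ref{thm:main2}. The resulting Lagrangians allow us to cancel one factor of $X\times X$, which proves Theorem~\ref{thm:main1}.

\section{Algebraic symplectic germs}\label{sec:germs}

In this section we restate surface decomposability as a local property, describe some operations which preserve it, and show that it specializes.

\subsection{Split germs}

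By a \emph{germ} we mean the germ of a smooth complex algebraic variety at a point. A holomorphic map of germs is \emph{algebraic} if its components are algebraic over the field of rational functions. Equivalently, it is given by a morphism on an \'etale neighborhood. The inverse and implicit function theorems hold for algebraic maps. In this section all maps, forms and submanifolds of germs are algebraic. If $P$ has a symplectic form $\sigma_P$, we write $\ov P$ for $(P,-\sigma_P)$. Products carry the sum of the forms.

\begin{defi}
A symplectic germ is \emph{split} if it is isomorphic to a product of symplectic germs of dimension $2$.
\end{defi}

\'Etale morphisms are open, so the points at which a smooth symplectic variety is split form a Zariski open set.

\begin{lemm}\label{lem:global}
A projective {\rm HK} manifold $X$ is surface decomposable if and only if it is split at some point.
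\end{lemm}

\begin{proof}
A surface decomposition gives a splitting at a general point. Conversely, a splitting gives a variety with \'etale maps to $X$ and to a product of quasi-projective symplectic surfaces. Compactifying and resolving, we get $\phi$ and $\psi$ as in the definition, with rational forms $\sigma_i$. These forms are holomorphic, because $\deg(\psi)\sum\sigma_i$ is the trace of the holomorphic form $\phi^*\sigma_X$.
\end{proof}

\begin{lemm}\label{lem:transfer}
Let $P$ and $Q$ be symplectic germs.
\begin{enumerate}[{\rm(a)}]
\item If $Q$ is split and there is a Lagrangian submanifold $\Gamma\subset P\times Q$ such that $\Gamma\to P$ is a submersion, then $P$ is split.
\item If $P\times Q$ is split and $Q$ contains a Lagrangian submanifold $\Lambda$, then $P$ is split.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Write $Q=\Sigma_1\times\dots\times\Sigma_m$. We argue by induction on $m$. A tangent vector to $\Gamma$ of the form $(u,0)$ is orthogonal to the image of $T\Gamma$ in $TP$, so it is zero. Thus $\Gamma\to Q$ is an immersion. If $\Gamma\to P$ is an isomorphism, then $\dim P=\dim Q$ and $P\cong\ov Q$ is split.

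Otherwise $T\Gamma$ contains a nonzero vector $k=(0,k_1,\dots,k_m)$, say with $k_m\ne0$. Choose a smooth curve $\ell\subset\Sigma_m$ which is not tangent to $k_m$, and let $\Gamma'\subset\Gamma$ be its preimage. Then $T\Gamma=T\Gamma'\oplus\CC k$, so $\Gamma'\to P$ is a submersion. The map
\[
\Gamma'\longrightarrow P\times\Sigma_1\times\dots\times\Sigma_{m-1}
\]
is an immersion, because a nonzero vector $(0,\dots,0,u)$ with $u\in T\ell$ is not orthogonal to $k$. Its image is isotropic and has half the dimension, so the inductive hypothesis applies.

(b) Apply (a) to $\Delta_P\times\Lambda\subset P\times\ov{P\times Q}$.
\end{proof}

\subsection{Integrable hypersurfaces}

Let $D$ be a smooth hypersurface in a symplectic germ $Q$. The kernel of $\sigma_Q|_D$ is the \emph{characteristic foliation}, which has rank one. We call $D$ \emph{integrable} if there are a symplectic germ $\Sigma$ and a submersion $\pi\colon D\to\Sigma$ with $\pi^*\sigma_\Sigma=\sigma_Q|_D$. We then call $\Sigma$ the \emph{reduction} of $D$. It has dimension $\dim Q-2$, and the fibers of $\pi$ are the leaves.

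\begin{lemm}\label{lem:uniruled}
A smooth local branch $D$ of a uniruled prime divisor in a projective {\rm HK} manifold is integrable.
\end{lemm}

\begin{proof}
On a resolution of the divisor, the $2$-form is pulled back from the base $B$ of the maximal rationally connected fibration. The form has corank one, so the general fibers are curves and are leaves. Let $\pi\colon D\to\Sigma$ be the holomorphic projection along the leaves onto an algebraic transversal $\Sigma\subset D$. Every $g\in\CC(B)$ satisfies $g=g|_\Sigma\circ\pi$. The functions $g|_\Sigma$ contain a transcendence basis for $\Sigma$, so $\pi$ is algebraic.
\end{proof}

For the next two results, let $\Theta=\{\theta=0\}\subset P\times Q$ be an integrable hypersurface with reduction $\pi\colon\Theta\to M$. We write $(d_x\theta,d_y\theta)\neq0$ for the differential of $\theta$ at the base point $(x,y)$.

\begin{lemm}\label{lem:slice}
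Let $D\subset Q$ be integrable with reduction $\Sigma$, and suppose that $d_y\theta$ is nonzero on the characteristic line of $D$. Then the two maps
\[
P\times\Sigma\longleftarrow\Theta\cap(P\times D)\longrightarrow M
\]
are isomorphisms, and the resulting isomorphism $P\times\Sigma\cong M$ is symplectic.
\end{lemm}

\begin{proof}
The left map is an isomorphism by transversality. The two symplectic forms have the same pull-back, namely the restriction of $\sigma_P+\sigma_Q$. Hence the right map is an immersion between germs of equal dimension.
\end{proof}

\begin{prop}\label{prop:isotopy}
Suppose that $Q$ is split of dimension $4$ and that $d_y\theta\ne0$. Let $\xi\in T_xP$ be the vector corresponding to $d_x\theta$ under $\sigma_P$. Then there is an algebraic map $h\colon P\times(\CC,0)\to P$ such that each $h_s=h(\cdot,s)$ preserves $\sigma_P$, and
\[
h_0=\mathrm{id},\qquad \partial_sh(x,0)=\xi .
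\]
\end{prop}

\begin{proof}
Write $Q=\Sigma_1\times\Sigma_2$. The Hamiltonian vector of $\theta$ at the base point is $(\xi,\xi_1,\xi_2)$, and we may assume $\xi_1\ne0$. Choose a function $s$ on $\Sigma_1$, vanishing at the base point, with $ds(\xi_1)=1$. The restriction of $d\theta$ to $T\Sigma_1$ has kernel $\CC\xi_1$, so it is nonzero on $\ker ds$. Therefore both
\[
(\pr_P,\pr_{\Sigma_2},s)\colon\Theta\to P\times\Sigma_2\times\CC
\qquad\text{and}\qquad(\pi,s)\colon\Theta\to M\times\CC
\]
are local isomorphisms. The form $\sigma_{\Sigma_1}$ vanishes on the level sets of $s$. We thus get an algebraic family of local symplectic isomorphisms $\beta_s\colon P\times\Sigma_2\to M$. Put $g_s=\beta_s^{-1}\circ\beta_0$. This map follows the leaves of $\Theta$ from level $0$ to level $s$. Hence $g_0=\mathrm{id}$, and the initial velocity of the base point is $(\xi,\xi_2)$.

Choose two transverse smooth curves $\ell,\ell'\subset\Sigma_2$ through the base point. By the implicit function theorem there is a unique $u=u(x',s)\in\ell$ with $g_s(x',u)\in P\times\ell'$. Set $h_s(x')=\pr_P\,g_s(x',u)$. This map preserves $\sigma_P$, because $\sigma_{\Sigma_2}$ vanishes on $\ell$ and on $\ell'$. The two formulas follow from $g_0=\mathrm{id}$.
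\end{proof}

\subsection{Specialization}

\begin{prop}\label{prop:special}
Let $\cX\to\DD$ be a smooth projective family of {\rm HK} manifolds over a smooth irreducible curve. If the general fiber is surface decomposable, then every fiber is.
\end{prop}

\begin{proof}
Let $A$ be the local ring of $\DD$ at a point $0$, with uniformizer $t$ and fraction field $k$. Let $\sigma$ be a relative symplectic form over $A$. After a finite base change, there are a finite extension $K$ of $k(\cX)$, subfields $K_1,\dots,K_n\subset K$ of transcendence degree $2$ over $k$, and forms $\sigma_i\in\Omega^2_{K_i/k}$ with $\sigma=\sum\sigma_i$. Extend the valuation of the fiber $X_0$ to $K$, and call $\kappa$ its residue field. By Abhyankar's lemma we may assume, after a further base change, that $t$ is a uniformizer of this valuation.

Consider an intermediate field $k\subset K'\subset K$, with valuation ring $O'$ and residue field $\kappa'$. The transcendence degree of a residue field extension is at most that of the field extension. Applying this to $K/K'$ and to $K'/k$, we get $\operatorname{trdeg}_\CC\kappa'=\operatorname{trdeg}_kK'$. So $O'$ is a divisorial valuation ring, and it is essentially smooth over $A$. The module $\Omega^2_{O'/A}$ is free, and its reduction $\Omega^2_{\kappa'}$ injects into $\Omega^2_\kappa$. Hence a form defined over $K'$ and integral over $K$ lies in $\Omega^2_{O'/A}$.

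Now take $K'=K_1\cdots K_n$. Since $\sigma^n\ne0$, the fields $K_i$ are algebraically independent and $K/K'$ is finite. The reduction of $\sigma^n$ is a nonzero top form on $\kappa'$. It is holomorphic on a smooth projective model, because its pull-back to $\kappa$ is. Therefore $\kappa'$ is not ruled.

Let $O_i$ be the valuation ring of $K_i$. The ring $O'$ dominates a localization of $O_1\otimes_A\dots\otimes_AO_n$, which is a regular local ring with fraction field $K'$. An exceptional divisor over a regular scheme is ruled, by Abhyankar's theorem \cite[Theorem~VI.1.2]{Kol96}. So $O'$ equals this localization, and
\[
\Omega_{O'/A}=\textstyle\bigoplus_i\Omega_{O_i/A}\otimes O'.
\]
It follows that each $\sigma_i$ is integral and that the residue fields of the $O_i$ are algebraically independent. Reducing $\sigma=\sum\sigma_i$ modulo $t$, we see that $X_0$ is split at a general point.
\end{proof}

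\section{Complexes on a hyper-K\"ahler fourfold}\label{sec:complexes}

In this section we deform moduli spaces of sheaves on a K3 surface inside a single moduli space of twisted complexes on a family of fourfolds. Both main theorems are trivial for $n=1$, so from now on $n\ge2$.

\subsection{Statement of the results}

Fix $n$ and $\gamma$. Let $S$ be a K3 surface with $\Pic(S)=\ZZ h$, with $h$ ample, such that $H:=\gamma h$ satisfies $H^2=2n$. The system $|H|$ is base point free of dimension $n+1$, and its smooth members have genus $n+1$. For $Z\in S^{[n]}$ and $W\in S^{[2]}$ we have the Mukai vectors
\[
\vv:=v(\cI_Z(H))=(1,H,1),\qquad \ww:=v(\cI_W^\vee)=(1,0,-1),
\]
where $(\cdot)^\vee$ is the derived dual. They satisfy $\vv^2=2n-2$, $\ww^2=2$ and $(\vv,\ww)=0$. Put $N=\ZZ\vv\oplus\ZZ\ww$.

Let $Y_0=S^{[2]}$, and write $H^2(Y_0,\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta$ as usual. The class $\eta:=H-\delta$ is ample. Indeed, if $(n,\gamma)\neq(4,2)$, then $H$ embeds $S$ as a surface without lines, and $\eta$ defines the finite map $W\mapsto\langle W\rangle$ to a Grassmannian. If $(n,\gamma)=(4,2)$, the nef cone is spanned by $h$ and $3h-2\delta$, see \cite[Section~13]{BM14}.

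For $\uu=(r,c,s)\in H^*(S,\mathbb Q)$ we set
\[
\alpha(\uu)=c-\tfrac{r+s}2\,\delta,\qquad\rho(\uu)=s-r .
\]
Then
\begin{equation}\label{eq:form}
\uu^2=q_{Y_0}(\alpha(\uu))+\tfrac12\rho(\uu)^2,\qquad\alpha(\vv)=\eta,\qquad\alpha(\ww)=0 .
\end{equation}
We have $\ker\rho=\ww^\perp$, and $\alpha$ maps $N^\perp$ isometrically onto $\eta^\perp$.

Let $\cY\to T$ be a polarized family over a smooth variety which induces the universal deformation of $(Y_0,\eta)$ at a point $0\in T$. We freely replace $T$ by \'etale neighborhoods of $0$. The $\mu_2$-gerbe of square roots of $\cO_{Y_0}(\delta)$ then extends to a $\mu_2$-gerbe on $\cY$. By a \emph{twisted complex} we mean a perfect complex of weight one on this gerbe. On the central fiber there is a twisted line bundle $\cO(\delta/2)$. Let $\Phi\colon\Db(S)\to\Db(Y_0)$ be the functor whose kernel is the universal ideal sheaf, and put
\[
\Psi(E):=\Phi(E)\otimes\cO(\delta/2).
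\]

We call a complex $R$ \emph{simple} if $\Hom(R,R)=\CC$ and $\Ext^{<0}(R,R)=0$. Simple twisted complexes on the fibers of $\cY\to T$ are parametrized by an algebraic space $\cM\to T$, locally of finite type, and universal complexes exist \'etale locally (\cite{Lie06}, \cite[Section~4.1]{Per26}). Near a point of the diagonal, two simple complexes are isomorphic exactly when there is a nonzero map between them. So the diagonal of $\cM$ is an immersion, and the smooth locus of $\cM\to T$ is a complex manifold, possibly not Hausdorff.

This smooth locus has a relative $2$-form $\sigma$, constructed as in \cite{KM09}. Let $\cR$ be a family of twisted complexes on $Y_t$ over a smooth base $B$. We take the component of $\ch_2(\cR)\in H^2(\Omega^2_{B\times Y_t})$ in $H^0(\Omega_B^2)\otimes H^2(\cO_{Y_t})$. We do this relatively over $T$, with a fixed trivialization of the line bundle with fibers $H^2(\cO_{Y_t})$. The construction commutes with pull-back and is additive in exact triangles.

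The gerbe has order two, so
\[
\mathsf D(R):=R^\vee[-1]
\]
defines an involution of $\cM$ over $T$. It satisfies $\mathsf D^*\sigma=-\sigma$.

\begin{prop}\label{prop:smooth}
Let $E\in\Db(S)$ be simple, with $0\ne v(E)\in N$. Then $\Psi(E)$ is simple, and $\cM\to T$ is smooth at $\Psi(E)$ of relative dimension $v(E)^2+2$.
\end{prop}

For the second result, let $K$ be either a projective HK moduli space of stable sheaves on $S$ with primitive Mukai vector $\uu\in N$, or the space $S^{[2]}$ of the complexes $\cI_W^\vee$, with $\uu=\ww$. We denote by $\mu_\uu\colon\uu^\perp\to H^2(K,\ZZ)$ the Mukai isometry \cite{Yos01}.

\begin{prop}\label{prop:compact}
The functor $\Psi$ identifies $K$ with an open subset of $\cM_0$. This subset has an analytic neighborhood $\cK\subset\cM$ which is a smooth proper family of {\rm HK} manifolds $K_t$ over a ball $T^\circ\ni0$, with $K_0=K$. Moreover:
\begin{enumerate}[{\rm(a)}]
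\item The form $\sigma$ is symplectic on $K_t$. The period of $K_t$ is the image of the period of $Y_t$ under $\mu_\uu\circ\alpha^{-1}\colon\eta^\perp\to\mu_\uu(N^\perp)$.
\item The manifold $K_t$ is projective and birational to a component of $\cM_t$, and the inclusion $K_t\subset\cM_t$ is algebraic at every point.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:smooth}}

By \cite[Theorem~3.1]{Add16}, the composition of $\Phi$ with its right adjoint is $\mathrm{id}\oplus[-2]$, at the level of kernels. Thus
\begin{equation}\label{eq:addington}
\RHom(\Psi E,\Psi E')\cong\RHom(E,E')\oplus\RHom(E,E')[-2],
\end{equation}
also in families, and the inclusion of the first summand is induced by $\Psi$. For $E$ simple, it follows that $\Psi E$ is simple, that $\Psi$ is bijective on $\Ext^1$, and that $\dim\Ext^2(\Psi E,\Psi E)=2$.

For $a\in H^2(Y_0)$, let $a^*\in H^6(Y_0)$ be the class representing $q_{Y_0}(a,\cdot)$.

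\begin{lemm}\label{lem:mukai}
Let $\alpha=\alpha(v(E))$ and $\rho=\rho(v(E))$. Then
\begin{equation}\label{eq:mukai}
\ch(\Phi E)\,e^{\delta/2}\sqrt{\td_{Y_0}}=\rho-\alpha-\alpha^*-\tfrac\rho2[\mathrm{pt}].
\end{equation}
\end{lemm}

\begin{proof}
Let $b\colon\mathrm{Bl}_\Delta(S\times S)\to Y_0$ be the double cover, and let $p_1,p_2$ be the projections to $S$. The exceptional divisor has class $b^*\delta$. With $E^{[2]}=b_*p_1^*E$, we have an exact triangle
\begin{equation}\label{eq:taut}
\Phi(E)\longrightarrow R\Gamma(E)\otimes\cO\longrightarrow E^{[2]}.
\end{equation}
In $K$-theory, $b^*E^{[2]}=p_1^*E+p_2^*E\otimes b^*\cO(-\delta)$. Write $v(E)=(r,c,s)$, and let $o$ be the class of the surface of subschemes through a fixed point. Since $p_1=p_2$ on the exceptional divisor, we obtain
\[
\ch(\Phi E)e^{\delta/2}=(r+s)\sinh(\delta/2)+(\rho-c-\rho\,o)\cosh(\delta/2).
\]
On $Y_0$ we have $c_2=24\,o-3\delta^2$, $\delta^2c=-2c^*$, $\delta^3=-6\delta^*$, $\delta^4=12$ and $o\,\delta^2=-1$. So the right hand side equals
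\[
\rho-\alpha-\tfrac{\rho}{24}c_2+\tfrac14\alpha^*+\tfrac{5\rho}{32}[\mathrm{pt}].
\]
Multiply by $\sqrt{\td}=1+\frac1{24}c_2+\frac{25}{32}[\mathrm{pt}]$, and use $c_2\,\alpha=30\alpha^*$ and $c_2^2=828$.
\end{proof}

We use the semiregularity theorem in the following form \cite[Theorems~3.2 and~4.1]{Per26}, which rests on \cite{Pri24}. The morphism $\cM\to T$ is smooth at $R\in\cM_0$ provided that:
\begin{enumerate}[(i)]
\item the twisted Chern character of $R$ extends to a flat family of Hodge classes over $T$;
\item the semiregularity map $\Ext^2(R,R)\to HH_{-2}(Y_0)$ is injective.
\end{enumerate}
For $R=\Psi E$ the twisted Chern character is $\ch(\Phi E)e^{\delta/2}$. As $\alpha$ is a multiple of $\eta$, condition (i) follows from Lemma~\ref{lem:mukai}.

For (ii) it is enough to show that the image has dimension at least $2$. The semiregularity map is linear over Hochschild cohomology, so its image contains $HH^2(Y_0)\cdot\ch(\Phi E)$. By \cite{CRV12}, this space is isomorphic to the space of contractions of $\ch(\Phi E)\sqrt{\td}$ with
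\[
H^2(\cO_{Y_0})\oplus H^1(T_{Y_0})\oplus H^0(\Lambda^2T_{Y_0}).
\]
Multiplication by $e^{\delta/2}$ normalizes this space of operators. We may therefore contract with the class \eqref{eq:mukai} instead.

A generator $\omega$ of $H^2(\cO_{Y_0})$ gives $\rho\omega-\alpha\omega\in H^{0,2}\oplus H^{1,3}$. This is nonzero, since $(\alpha,\rho)\neq0$. If $\rho\ne0$, the Poisson bivector gives a class with nonzero component in $H^{2,4}$. If $\rho=0$, then $\alpha\neq0$, and a suitable element of $H^1(T_{Y_0})$ gives a class with nonzero component in $H^{0,2}$. In both cases we have two independent classes. \qed

\subsection{Proof of Proposition~\ref{prop:compact}}

The map $K\to\cM_0$ is bijective on tangent spaces, so it is a local isomorphism by Proposition~\ref{prop:smooth}. For distinct $E,E'\in K$ we have $\Hom(\Psi E,\Psi E')=0$ by \eqref{eq:addington}. By semicontinuity, these two points have disjoint neighborhoods in $\cM$. Since $K$ is compact, it has a Hausdorff neighborhood. After shrinking, this neighborhood is smooth and proper over a ball. Its fibers are small deformations of $K$, so they are HK.

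(a) Fix $E\in K$. By Proposition~\ref{prop:smooth} we may assume that $\Psi E$ extends to a twisted complex $G$ on $\cY$. If $\cR$ is a local universal complex, then $\cR\otimes\RHom_{\cY/T}(G,\cR)^\vee$ is insensitive to scalar automorphisms of $\cR$. So it is globally defined, and it is a quasi-universal complex of similitude $\chi(\Psi E,\Psi E)=-2\uu^2\ne0$.

Take the K\"unneth component of its $\ch_2$ in $H^2(K_t)\otimes H^2(Y_t)$, and contract it with $q_{Y_t}$. We get a flat family of morphisms of Hodge structures $\nu_t\colon\eta^\perp\to H^2(K_t)$. By construction, $\nu_t$ sends a generator of $H^{2,0}(Y_t)$ to a nonzero scalar times $\sigma|_{K_t}$.

We compute $\nu_0$. Let $\epsilon\in H^2(K)\otimes H^*(S)$ be the K\"unneth component of the Mukai vector of a quasi-universal family on $K\times S$. Up to a nonzero constant, $\mu_\uu(e)=(\epsilon,e)$. By Grothendieck--Riemann--Roch and Lemma~\ref{lem:mukai}, the class defining $\nu_0$ is a nonzero multiple of $(\mathrm{id}\otimes\alpha)(\epsilon)$, modulo $H^2(K)\otimes\eta$. By \eqref{eq:form}, $\nu_0\circ\alpha$ is then a nonzero multiple of $\mu_\uu$ on $N^\perp$. This proves (a).

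(b) By (a), a generator of $\mu_\uu(N\cap\uu^\perp)$ is a Hodge class of positive square on $K_t$. So $K_t$ is projective \cite{Huy99}. Consider the component of $\cM_t$ containing $K_t$. Its rational functions restrict to meromorphic, hence rational, functions on $K_t$, and they separate general points. Thus the two function fields coincide. \qed

\medskip

We apply the proposition twice. For the complexes $\cI_W^\vee$ and $e\in\ww^\perp$, we have $\mu_\ww(e)=\pm c_1(\Phi(e))=\mp\alpha(e)$. By (a) and the local Torelli theorem, the resulting family is isomorphic to $\cY$ over $T^\circ$, as a deformation of $S^{[2]}$. We identify the two, and we give $Y_t$ the form $\sigma_Y:=-\sigma$.

For the sheaves $\cI_Z(H)$ we obtain a family $\cX\to T^\circ$ with $X_0=S^{[n]}$, and we put $\sigma_X:=\sigma$. By (a), this is the universal deformation of $(X_0,\lambda)$, where
\[
\lambda:=c_1(H^{[n]})=\pm\mu_\vv(\ww),\qquad q_{X_0}(\lambda)=2,\qquad\dv(\lambda)=\gcd(\gamma,2n-2)=\gamma .
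\]
The class $\lambda$ lies in the positive cone. It need not be ample on $X_0$, but it is ample on $X_t$ whenever $\Pic(X_t)=\ZZ\lambda$.

\section{The special fiber}\label{sec:special}

In this section we describe the involution $\mathsf D$ and the hypersurface $\Theta$ on the special fiber, in terms of curves in $|H|$.

\subsection{Residuation and duality}

Let $X_0^\circ\subset S^{[n]}$ be the dense open set of those $Z$ which lie on a smooth curve $C\in|H|$ and for which $U_Z:=H^0(\cI_Z(H))$ has dimension $2$. By Riemann--Roch, the second condition says that $h^0(C,Z)=h^0(C,K_C-Z)=1$. The base scheme $B_Z$ of the pencil $U_Z$ is a canonical divisor on $C$, and the residual divisor
\[
\iota(Z):=B_Z-Z
\]
is again in $X_0^\circ$. This is Beauville's involution \cite{Bea83,OG05}. The morphism
\[
U\colon X_0^\circ\longrightarrow\Gr(2,H^0(H)),\qquad Z\longmapsto U_Z,
\]
has finite fibers, and both sides have dimension $2n$.

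\begin{lemm}\label{lem:dual}
On $X_0^\circ$ we have $\mathsf D=\iota$. This involution has fixed points.
\end{lemm}

\begin{proof}
Put $E=\cI_Z(H)$ and $E'=\cI_{\iota(Z)}(H)$. Neither has higher cohomology. Complete the evaluation map to a triangle
\[
G\xrightarrow{\ a\ }U_Z\otimes\cO_S\longrightarrow E .
\]
The dual triangle shows that $G^\vee$ is a sheaf, and that it is an extension of $\mathscr Ext^1(E,\cO_S)$ by $\cI_{B_Z}(H)$. It is torsion free: $G$ has no cohomology in degrees $\ge2$, so $\Hom(\cO_p,G^\vee)=\Hom(G,\cO_p[-2])=0$ for every point $p$. Hence $G^\vee=\cI_{Z'}(H)$ with $Z'\subset B_Z\subset C$. Comparing local lengths gives $G^\vee=E'$. The map $a$ is bijective on $H^2$, so $a^\vee$ is the evaluation map of $E'$.

Let $i\colon\cO\to\cO_S^{[2]}$ and $j\colon\cO_S^{[2]}\to\cO(-\delta)$ be the inclusion and the projection for $\cO_S^{[2]}=\cO\oplus\cO(-\delta)$. By \eqref{eq:taut} and the octahedral axiom,
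\[
\Phi(E)[1]\cong\Cone\big(j\circ a^{[2]}\big),\qquad
\Phi(E')[1]\cong\Cone\big((a^\vee)^{[2]}\circ i\big).
\]
Duality for the double cover $b$ gives a natural isomorphism $(G^{[2]})^\vee\cong(G^\vee)^{[2]}(\delta)$. Under it $i^\vee$ is a multiple of $j(\delta)$, because $\Hom(\cO(\delta),\cO)=0$. So the first of the two maps above, twisted by $\cO(\delta)$, is dual to the second. We obtain $\Phi(E)(\delta)[1]\cong\Phi(E')^\vee$, that is, $\Psi(E)\cong\mathsf D\Psi(E')$.

Every smooth curve $C$ of positive genus has a theta characteristic with $h^0=1$ \cite[Chapter~IIIb, \S1]{Mum84}. For $C\in|H|$, its divisor $Z$ lies in $X_0^\circ$ and satisfies $B_Z=2Z$.
\end{proof}

\subsection{The theta hypersurface}

We call a pair $(Z,W)\in X_0^\circ\times Y_0$ \emph{admissible} if $W=\{p,p'\}$ consists of two distinct points of $C\setminus B_Z$, for a smooth member $C$ of the pencil $U_Z$. Near such a pair we choose a basis $s_0,s_1$ of $U_Z$, varying regularly with $Z$, such that $s_0$ defines $C$ at the given pair.

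\begin{prop}\label{prop:theta}
Near an admissible pair there are a hypersurface $\Theta=\{\theta=0\}\subset\cX\times_{T^\circ}\cY$, smooth over $T^\circ$, and a map $\pi\colon\Theta\to\cM$ over $T^\circ$, with the following properties.
\begin{enumerate}[{\rm(a)}]
\item Each $\Theta_t\subset X_t\times Y_t$ is an integrable hypersurface, with reduction map $\pi$.
\item On the central fiber, up to a unit,
\begin{equation}\label{eq:theta}
\theta(Z,W)=\frac{s_0}{s_1}(p)-\frac{s_0}{s_1}(p').
\end{equation}
\item On the central fiber, $\pi(Z,W)=\Psi\big(\cO_C(\iota(Z)+W)\big)$, where $C\in|H|$ is the curve through $Z$ and $W$.
\end{enumerate}
\end{prop}

\begin{proof}
The complex $\RHom(\cI_W^\vee,\cI_Z(H))=R\Gamma(\cI_{Z\cup W}(H))$ is represented by the restriction map $U_Z\to H^0(H|_W)$. This map has corank one at the given pair, and its determinant is \eqref{eq:theta}.

Let $\cR_Y$ and $\cR_X$ be universal complexes on \'etale charts of $\cM$ at $W$ and at $Z$. By \eqref{eq:addington}, the relative complex $\RHom(\cR_Y,\cR_X)$ has a minimal local model which is free of rank one in each of the degrees $0,1,2,3$. Let $\theta$ be its first differential. Then (b) holds. In particular $d_y\theta\ne0$, so $\Theta$ is smooth over $T^\circ$. Over $\Theta$, the generator in degree $0$ gives a family of nonzero maps $\cR_Y\to\cR_X$.

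On the central fiber these maps are the images under $\Psi$ of the maps $\cI_W^\vee\to\cI_Z(H)$ given by the equation of $C$. Away from $W$, the cone is $\cO_C(H-Z)$. Away from $Z$, the map is dual to $\cO_S(-H)\to\cI_W$, whose cokernel is $\cO_C(-W)$, so the cone is $\cO_C(H+W)$. Thus the cone is
\[
\cO_C(H-Z+W)\cong\cO_C(\iota(Z)+W).
\]
This is a simple sheaf with Mukai vector $\vv-\ww$. Hence the cones define a map $\pi\colon\Theta\to\cM$ which satisfies (c). By Proposition~\ref{prop:smooth}, $\cM$ is smooth over $T$ of relative dimension $2n+2$ at the image point.

By Proposition~\ref{prop:compact}(b), both $\theta$ and $\pi$ are algebraic on each fiber. Additivity of $\sigma$ gives $\pi^*\sigma=(\sigma_X+\sigma_Y)|_{\Theta_t}$. This form has rank $2n+2$. So $\pi$ is a submersion and $\sigma$ is symplectic on its image, which proves (a).
\end{proof}

A tangent vector $k\in T_ZX_0$ induces a first order variation $\dot s_0$ of $s_0$. By \eqref{eq:theta}, up to a nonzero scalar independent of $k$,
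\begin{equation}\label{eq:dtheta}
d_x\theta(k)=\frac{\dot s_0}{s_1}(p)-\frac{\dot s_0}{s_1}(p').
\end{equation}
Let $F_0\subset X_0^\circ$ be a component of the fixed locus of $\iota$. It is smooth and Lagrangian, by Lemma~\ref{lem:dual}.

\begin{lemm}\label{lem:span}
For general $Z\in F_0$ there are admissible pairs $(Z,W_1),\dots,(Z,W_n)$ whose covectors $d_x\theta$ restrict to a basis of $T_Z^*F_0$.
\end{lemm}

\begin{proof}
The map $U$ has finite fibers, so its differential is injective on $T_ZF_0$ for general $Z\in F_0$. Suppose that $k\in T_ZF_0$ is annihilated by the covectors of all admissible pairs $(Z,W)$. Let $C=\{s_0=0\}$ be any smooth member of the pencil. By \eqref{eq:dtheta}, the function $\dot s_0/s_1$ is constant on $C$, and so $\dot s_0\in U_Z$. Such sections $s_0$ span $U_Z$. Hence $dU(k)\in\Hom(U_Z,H^0(H)/U_Z)$ vanishes, and $k=0$.
\end{proof}

\section{Exchanging points}\label{sec:exchange}

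\subsection{Statement of the result}

Fix a countable field over which the moduli space of pairs $(X,\lambda)$ is defined. We call $t\in T^\circ$ \emph{very general} if $\Pic(X_t)=\ZZ\lambda$ and the moduli point of $(X_t,\lambda)$ lies on no proper subvariety defined over that field. Since $\cX$ is the universal deformation of $(X_0,\lambda)$, the other points lie in countably many proper analytic subsets of $T^\circ$. We choose a smooth algebraic curve $\DD\subset T$ through $0$ whose germ is contained in none of them. Then $\DD$ has very general points arbitrarily close to $0$.

\begin{prop}\label{prop:split}
For $t\in\DD$ close to $0$:
\begin{enumerate}[{\rm(a)}]
\item $X_t\times\ov X_t$ is split at a general point;
\item $Y_t$ is split at a general point.
\end{enumerate}
\end{prop}

\subsection{Uniruled divisors}

Let $\Gamma\subset S$ be an integral rational curve \cite{MM83}, and let
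\[
D_0=\{W\in S^{[2]}:W\cap\Gamma\ne\emptyset\}.
\]
This is a uniruled prime divisor. Near a general point $\{p,z\}$, with $p\in\Gamma$, its reduction map is $\{p,z\}\mapsto z\in S$.

By \cite[Theorem~1.4]{MP25}, every integral uniruled divisor in a fiber of a projective family of $\mathrm{K3}^{[n]}$-type \emph{regenerates}: it is a component of the special fiber of a flat family of uniruled divisors. We apply this to $D_0$ and to the restriction of $\cY$ to $\DD$. We allow finite base changes of $\DD$, which do not affect Proposition~\ref{prop:split}.

After such a base change, the normalization of the family of divisors has reduced special fiber. Over a general point of $D_0$, it is then smooth over $\DD$ and immersed in $\cY$. So there is a dense open set $D_0^\circ\subset D_0$ with the following property. The germ of $D_0$ at any point of $D_0^\circ$ extends to a smooth family of hypersurface germs $D_t\subset Y_t$, each a branch of a uniruled divisor. By Lemma~\ref{lem:uniruled} the $D_t$ are integrable. Their reductions $\Sigma_t$ are surfaces, and the projections $D_t\to\Sigma_t$ depend holomorphically on $t$.

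\subsection{Proof of Proposition~\ref{prop:split}}

Near a general point $Z\in X_0$ we use the points of the residual scheme $\iota(Z)=\{z_1,\dots,z_n\}$ as local coordinates.

Let $(z_0,z_1,\dots,z_n)\in S^{n+1}$ be general. These points lie on a unique curve $C\in|H|$. This curve is general in $|H|$, so it is smooth and transverse to $\Gamma$. Choose $p\in C\cap\Gamma$. The tuples $(C,p,z_0,\dots,z_n)$ form an irreducible variety, and each map $(p,z_i)$ from it to $\Gamma\times S$ is dominant. Hence $\{p,z_i\}\in D_0^\circ$ for all $i$.

Put $Z=\iota(\{z_1,\dots,z_n\})$ and $W=\{p,z_0\}$. The pencil $U_Z$ is general, so $B_Z$ misses $\Gamma$, and $(Z,W)$ is admissible. The characteristic line of $D_0$ at $W$ is $T_p\Gamma$. By \eqref{eq:theta}, $d_y\theta$ is nonzero on it. Proposition~\ref{prop:theta} and Lemma~\ref{lem:slice} give local algebraic symplectic isomorphisms
\begin{equation}\label{eq:beta}
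\beta_t\colon X_t\times\Sigma_t\longrightarrow\cM_t,
\end{equation}
holomorphic in $t$, with
\[
\beta_0(z_1,\dots,z_n;z_0)=\Psi\big(\cO_C(z_0+z_1+\dots+z_n+p)\big).
\]
The right hand side is symmetric in $z_0,\dots,z_n$. Repeat the construction with $z_0$ and $z_i$ interchanged, and with the same $p$. This gives maps $\beta'_t$ into the same germ of $\cM$. Therefore
\[
(\beta'_t)^{-1}\circ\beta_t\colon X_t\times\Sigma_t\longrightarrow X_t\times\Sigma'_t
\]
is a local algebraic symplectic isomorphism, and for $t=0$ it is the transposition of $z_0$ and $z_i$.

(a) Start from a general point $(z_1,\dots,z_n;z'_1,\dots,z'_n)\in S^{2n}$. Exchange $z_i$ with $z_i'$ for $i=1,\dots,n$ in turn. Each step involves a general point of $S^{n+1}$, so the construction applies. The composition is a local algebraic symplectic isomorphism
\[
G_t\colon X_t\times\Sigma_{1,t}\times\dots\times\Sigma_{n,t}\longrightarrow X_t\times\Sigma'_{1,t}\times\dots\times\Sigma'_{n,t},
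\qquad G_0(z;z')=(z';z).
\]
Its graph is Lagrangian in the product of $X_t\times\ov X_t$ with the split germ $\prod_i\Sigma_{i,t}\times\prod_i\ov{\Sigma'_{i,t}}$. The projection of the graph to $X_t\times X_t$ is a local isomorphism for $t=0$, and hence for small $t$. By Lemma~\ref{lem:transfer}(a), $X_t\times\ov X_t$ is split at some point, and so at a general point.

(b) For general $x\in X_t$ there is $x'$ such that $X_t\times\ov X_t$ is split both at $(x,x')$ and at $(x',x)$. Reordering the factors, we see that the product of its germs at $(x,x)$ and at $(x',x')$ is split. The second germ contains the diagonal as a Lagrangian. By Lemma~\ref{lem:transfer}(b), $X_t\times\ov X_t$ is split at $(x,x)$.

At the pair $(Z,W)$ considered above, the map $U$ is \'etale and $|H|$ separates $p$ from $z_0$. So $d_x\theta\ne0$ by \eqref{eq:dtheta}. Choose a nearby point $(x,y)\in\Theta_t\cap(X_t\times D_t)$ with $x$ general, and let $M$ be the germ of $\cM_t$ at $\pi(x,y)$. By \eqref{eq:beta}, the germ
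\[
(X_t,x)\times\ov M\cong(X_t,x)\times(\ov X_t,x)\times\ov\Sigma_t
\]
is split. The graph of $\pi$ is Lagrangian in the product of this germ with $(Y_t,y)$. It is submersive over $Y_t$, since $d_x\theta\neq0$. By Lemma~\ref{lem:transfer}(a), $Y_t$ is split at $y$. \qed

\section{Proofs of the main results}\label{sec:proofs}

In this section we fix a very general $t\in\DD$ close to $0$. The conclusions of both theorems assert the existence of finitely many varieties, morphisms and forms. If they hold for $(X_t,\lambda)$, then these data spread out, and the conclusions hold on a dense open subset of the moduli space.

\subsection{Proof of Theorem~\ref{thm:main2}}

Let $Z\in F_0$ and $W_1,\dots,W_n$ be as in Lemma~\ref{lem:span}. Let $\theta_1,\dots,\theta_n$ be the functions given by Proposition~\ref{prop:theta}. Near $Z$, the fixed locus of $\mathsf D$ on $\cX$ is smooth over $T^\circ$, with Lagrangian fibers $F_t$.

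\begin{lemm}
The submanifold $F_t$ is an open subset of $\Fix(\tau_\lambda)_+$.
\end{lemm}

\begin{proof}
The involution $\mathsf D$ preserves the component of $\cM_t$ containing $X_t$. By Proposition~\ref{prop:compact}(b), it induces a birational antisymplectic involution of $X_t$. Since $\Pic(X_t)=\ZZ\lambda$, this involution is biregular and fixes $\lambda$. It acts as $-1$ on the irreducible Hodge structure $\lambda^\perp$, so it is $\tau_\lambda$.

It remains to see that $F_t$ is not in the base locus of $|\lambda|$. We have $H^0(X_0,\lambda)=\Lambda^nH^0(S,H)$ by \cite[Section~5]{EGL01}. Moreover $Z$ is not a base point, because it imposes independent conditions on $|H|$. By Kodaira vanishing and Riemann--Roch,
\[
h^0(X_t,\lambda)=\binom{n+2}n=h^0(X_0,\lambda).
\]
So all sections extend along $\DD$, and there are no base points near $Z$.
\end{proof}

Consider the tuples $(x,y_1,\dots,y_n)\in F_t\times Y_t^n$ near $(Z,W_1,\dots,W_n)$ which satisfy $\theta_i(x,y_i)=0$ for all $i$. Since $d_y\theta_i\ne0$, they form a nonempty manifold. Since $d_x\theta_i|_{F_t}\ne0$, each of its $n$ projections to $Y_t$ is a submersion. By Proposition~\ref{prop:split}(b), we can choose a tuple such that $Y_t$ is split at every $y_i$.

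The covectors $d_x\theta_i$ still restrict to a basis of $T_x^*F_t$. As $F_t$ is Lagrangian, the corresponding vectors $\xi_i$ form a basis of $T_xX_t/T_xF_t$. Proposition~\ref{prop:isotopy} gives algebraic symplectic isotopies $h^i$ of $(X_t,x)$ with initial velocities $\xi_i$. Hence
\[
F_t\times(\CC^n,0)\longrightarrow X_t,\qquad(x',s_1,\dots,s_n)\longmapsto h^1_{s_1}\circ\dots\circ h^n_{s_n}(x')
\]
is an algebraic isomorphism of germs. It maps each $F_t\times\{s\}$ to a Lagrangian submanifold, and it is the identity on $F_t\times\{0\}$.

Let $f$ be its inverse followed by the projection to $\CC^n$. Then $f$ is a smooth morphism with Lagrangian fibers on an irreducible \'etale neighborhood of $x$. After shrinking this neighborhood, $f^{-1}(0)$ is irreducible and maps onto a dense subset of $\Fix(\tau_\lambda)_+$.

For the last assertion, take the closures in $X_t$ of the images of the components of the general fibers of $f$. They form an irreducible family, whose closure in the Chow variety is a Lagrangian covering family. Since $f$ is smooth, a limit of these cycles along a local section through $x$ contains $\Fix(\tau_\lambda)_+$. \qed

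\subsection{Proof of Theorem~\ref{thm:main1}}

By Theorem~\ref{thm:main2}, there is an algebraic Lagrangian germ through a general point $x'\in X_t$. By Proposition~\ref{prop:split}(a), the germ $(X_t,x)\times(\ov X_t,x')$ is split for general $x$ and $x'$. Lemma~\ref{lem:transfer}(b) shows that $X_t$ is split at $x$. So $X_t$ is surface decomposable, by Lemma~\ref{lem:global}.

The theorem therefore holds on a dense open subset of the moduli space. This space is irreducible, so every $(X,\lambda)$ is a fiber of a polarized family over a smooth curve whose general fiber lies in that subset. We conclude by Proposition~\ref{prop:special}. \qed

\section{Other polarizations}

When $\gamma=1$, the reduction of $\Theta$ is itself a germ of a projective HK manifold. This gives a second series of examples.

\begin{coro}
For each $n\ge2$, the moduli space of polarized {\rm HK} manifolds of $\mathrm{K3}^{[n+1]}$-type with square $2n(n-1)$ and divisibility $n$ has a component all of whose members are surface decomposable. In particular, smooth double EPW cubes are surface decomposable.
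\end{coro}

\begin{proof}
Take $\gamma=1$. Then $N$ is a primitive sublattice, and $\uu=\vv-\ww=(0,H,2)$ is primitive. Apply Proposition~\ref{prop:compact} to the moduli space $K$ of stable sheaves with vector $\uu$. We get the universal deformation of $K$ together with the class $\mu_\uu(\vv+(n-1)\ww)$, which has square $2n(n-1)$ and divisibility $n$.

The map \eqref{eq:beta} takes values in $K_t$. So $K_t$ is split at some point, by Theorem~\ref{thm:main1}. We may choose $\DD$ and $t$ to be very general for this family as well, and we conclude as in Section~\ref{sec:proofs}. For $n=2$ the moduli space is irreducible, and it contains the double EPW cubes \cite{IKKR19}.
\end{proof}

\begin{rema}
The equality $\ww^2=2$ was used in two essential ways. It makes $Y_t$ a fourfold, so that its uniruled divisors reduce to surfaces. It also provides the involution, and with it a first Lagrangian in $X_t$. For an arbitrary polarization we have a substitute for neither, and the problems of O'Grady and Voisin remain open in that generality.
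\end{rema}

\end{document}
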